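\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\disc}{disc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On the equidistribution of Galois orbits of special points}
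\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on any Shimura variety, the Galois orbits of a strict sequence of special points become equidistributed, as conjectured by Zhang. We assume neither a splitting condition nor the generalised Riemann hypothesis. The same result holds for special subvarieties of arbitrary dimension.
\end{abstract}

\section{Introduction}

Let $S$ be a Shimura variety, let $k\subset\CC$ be a number field containing its reflex field, and let $S^\circ$ be a geometrically connected component of $S$ defined over $k$. The invariant metric endows $S^\circ(\CC)$ with a probability measure $\mu_{S^\circ}$. A sequence $(x_n)$ of special points of $S^\circ$ is \emph{strict} if no proper special subvariety of $S^\circ$ contains infinitely many of its terms. The \emph{equidistribution conjecture} predicts that, for such a sequence and for every bounded continuous function $f$,
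\begin{equation}
\label{eq:conj}
\frac{1}{[k(x_n):k]}\sum_{x\in\Gal(\overline\Q/k)\,x_n} f(x)\longrightarrow \int f\,d\mu_{S^\circ}.
\end{equation}

This was formulated by Zhang \cite[Conjecture~2.2]{Zha}; see also Ullmo's survey \cite[Question~4.2]{Ull}. It is a strengthening of the Andr\'e--Oort conjecture, now a theorem \cite{PST}, according to which a strict sequence is Zariski dense.

\medskip

Our main result settles the conjecture.

\begin{theorem}
\label{thm:main}
The convergence \eqref{eq:conj} holds for every Shimura variety and every strict sequence of special points.
\end{theorem}

In particular, Galois orbits of strict sequences of CM points equidistribute in the moduli space $\mathcal{A}_g$ of principally polarised abelian varieties, for every $g$. The closest earlier results are the following.
\begin{enumerate}
\item The case of the modular curve is due to Linnik \cite{Lin} when a fixed prime splits in all the CM fields, and to Duke \cite{Duk} in general.
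\item On Hilbert and quaternionic Shimura varieties, subconvexity bounds give the equidistribution of full toric orbits, and of Galois orbits under further hypotheses \cite{Zha,Ven}.
\item Khayutin \cite{Kha} treated products of Shimura curves, for points whose coordinates have CM by the same maximal order, assuming two fixed split primes and no exceptional zero. For products of non-isomorphic curves, again under a splitting condition, see Saettone \cite{Sae}. The related mixing conjecture of Michel and Venkatesh was proved under GRH by Blomer, Brumley and Khayutin \cite{BBK}, and for CM points without GRH in a recent preprint of Kim \cite{Kim}.
\item Clozel and Ullmo \cite{CU} proved an analogue for strongly special subvarieties, which was extended by Ullmo and Yafaev \cite{UY}. Their tool is Ratner's theory, which does not apply to points.
\end{enumerate}

The proof goes by induction, and yields a statement about subvarieties of all dimensions. By a \emph{$k$-variety} we mean a closed subvariety $Y\subseteq S$ which is defined and irreducible over $k$. We call it \emph{special} if one of its geometric components is special, in which case they all are. We denote by $\mu_Y$ the normalised volume measure on $Y(\CC)$. Thus a special $k$-variety of dimension zero is the Galois orbit of a special point, with its uniform measure.

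\begin{theorem}
\label{thm:general}
Let $W$ be a special $k$-variety, and let $Y_n\subseteq W$ be special $k$-varieties. Assume that no special $k$-variety $V\subsetneq W$ contains infinitely many of the $Y_n$. Then $\mu_{Y_n}(f)\to\mu_W(f)$ for every bounded continuous function $f$.
\end{theorem}

\begin{corollary}
\label{cor:compact}
Every sequence of measures $\mu_{Y_n}$, with $Y_n$ a special $k$-variety, has a subsequence which converges to $\mu_W$ for some special $k$-variety $W$. In particular, Galois orbits of special points lose no mass at infinity.
\end{corollary}

Here is the idea. Let $Y$ be special, of large degree $\Delta$, and let $V\supset Y$ be minimal among the varieties whose degree is at most a small power of $\Delta$. Hecke operators at small split primes preserve $Y$, hence also $V$, and this forces $V$ to be special. If $\mu_Y$ were far from $\mu_V$ then, in a suitable congruence cover, a positive proportion of $Y$ would lie in a tiny part of $V$. We construct a polynomial with coefficients $0,\pm1$ which is extremely small on that part, but does not vanish on $V$. Since special points have small height, it vanishes on $Y$, and this contradicts the minimality of $V$.

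Several of these steps have a history. Playing large deviations against a spacing estimate is Linnik's method, in the form given by Ellenberg, Michel and Venkatesh \cite{EMV}. Comparing Galois and Hecke actions through B\'ezout's theorem is Edixhoven's idea, developed in \cite{EY,KY}, and the induction on special subvarieties follows \cite{KY,UY}. The auxiliary polynomial is in the spirit of Bombieri--Pila \cite{BP} and Masser \cite{Mas}. The new point is that, together with a height bound, it can take the place of Linnik's spacing estimate on an arbitrary Shimura variety.

\begin{remark}
Two of our inputs are quoted from preprints. One is the height bound of Pila, Shankar and Tsimerman \cite{PST}. The other is Liu's zero-free half-plane for Dedekind zeta functions \cite{Liu}, which extends \cite{OAI}. The latter is used only to produce small split primes (Corollary~\ref{cor:primes}). All the deep results we need are stated in \S\ref{sub:tools}.
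\end{remark}

\section{Proofs}

We write $S=\Sh_K(G,X)$, $d=\dim S$ and $\Gal_k=\Gal(\overline\Q/k)$. Theorem~\ref{thm:general} at some level implies it at every larger level, by lifting $W$ and the $Y_n$ and pushing measures forward. So we assume that $K=\prod_pK_p$ is neat. Let $\pi:\Sh\to S$ be the projective limit of the varieties $\Sh_{K'}$ over $k$. Its complex points are written $[z,a]$, with $z\in X$ and $a\in G(\A_f)$. The group $G(\A_f)$ acts on the right, and this action commutes with that of $\Gal_k$.

Fix an embedding $G\subseteq\GL_n$. All the primes that we choose are large. In particular $K_p=G(\Z_p)$ is hyperspecial, and contains every compact subgroup of $G(\Q_p)$ whose image lies in $G^{\ad}(\Z_p)$. The letters $c$ and $C$ denote positive constants which may change from line to line. Like the implied constants, they depend only on the data fixed here, unless otherwise stated. The real number $\Delta$ is always assumed to be large enough.

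\subsection{Degrees, heights and split primes}
\label{sub:tools}

Embed $S$ in a projective space over $k$ through its Baily--Borel compactification, by means of a power $\mathcal L$ of the canonical bundle. The curvature form $\omega$ of $\mathcal L$ defines the invariant metric. For a subvariety $Y$ of some $\Sh_{K'}$ we put $\deg Y=\int_{Y(\CC)}\omega^{\dim Y}$, and we also call this its volume. A \emph{modular form of weight $j$} is a section of $\mathcal L^j$ over $k$ on the Baily--Borel compactification of some $\Sh_{K'}$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] The volume of $Y$ is the degree of its closure with respect to $\mathcal L$ \cite{Mum}. Hence it is Galois invariant, and the zero divisor on $Y$ of a modular form of weight $j$ has volume at most $j\deg Y$.
\item[(F2)] A $k$-variety $Y$ is cut out by $k$-hypersurfaces of degree at most $\deg Y$. Its singular locus lies on a $k$-hypersurface of degree $O(\deg Y)$ which does not contain $Y$.
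\item[(F3)] The maps $z\mapsto\pi[z,a]$ are uniformly Lipschitz from $X$ to projective space, since $S$ is hyperbolically embedded in its Baily--Borel compactification \cite{Bor}.
\end{enumerate}

For $x\in S(\overline\Q)$, let $h(x)$ be its logarithmic Weil height and let $\deg x=[k(x):k]$. Fix a component $X^+$ of $X$, and finitely many $a_i\in G(\A_f)$ such that the images of the $X^+\times\{a_i\}$ cover $S(\CC)$. For $u\geq2$, let $X_u\subset X^+$ be the ball of radius $C_0\log u$ about a fixed point, and let $S_u\subseteq S(\CC)$ be the union of the images of the $X_u\times\{a_i\}$.

\begin{lemma}
\label{lem:thick}
If the constant $C_0$ is large enough, the following holds.
\begin{enumerate}
\item[(i)] The proportion of conjugates of $x\in S(\overline\Q)$ lying outside $S_u$ is $O((1+h(x))/u)$.
\item[(ii)] The injectivity radius of $S$ is at least $u^{-C}$ on $S_u$, and the fibres of $X_u\times\{a_i\}\to S$ have at most $u^C$ elements.
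\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth compactification of $S$ over $k$ with normal crossing boundary. By the product formula, the proportion of conjugates of $x$ within distance $e^{-u}$ of the boundary is $O((1+h(x))/u)$. By the Schwarz lemma on punctured polydiscs, the remaining points are at invariant distance $O(\log u)$ from a fixed compact set. This gives (i). An isometry of $X^+$ which moves a point of $X_u$ into $X_{2u}$ has matrix entries bounded by $u^C$ in the adjoint representation. Since the covering groups are torsion-free and have bounded denominators, (ii) follows.
\end{proof}

Let $x=\pi[z,a]$ be a special point, and let $\bar T$ be the image in $G^{\ad}$ of the Mumford--Tate torus of $z$. Fix a level $K^{\ad}\subset G^{\ad}(\A_f)$ containing the image of $K$. The \emph{discriminant} $\disc x$ is the absolute discriminant of the splitting field of $\bar T$, multiplied by the index of $\bar T(\A_f)\cap aK^{\ad}a^{-1}$ in the maximal compact subgroup of $\bar T(\A_f)$.

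\begin{theorem}[{\cite[Theorem~1.2]{PST} and \cite[Theorem~1]{BSY}}]
\label{thm:height}
Special points satisfy $h(x)\ll_\eps(\disc x)^\eps$ for every $\eps>0$, and $\disc x\ll(\deg x)^C$.
\end{theorem}

These results are stated for adjoint groups, and they pull back along the finite map to the adjoint variety. It follows that $h(x)\ll_\eps(\deg x)^\eps$, and that there are only finitely many special points of bounded degree.

\begin{theorem}[{\cite[Theorem~17.1]{Liu}}]
\label{thm:zerofree}
There is an absolute constant $\theta<1$ such that the Dedekind zeta function of any number field has no zero of real part greater than $\theta$.
\end{theorem}

\begin{corollary}
\label{cor:primes}
Let $\kappa=4/(1-\theta)$, and let $\Delta$ be large in terms of $A$. If a number field $E$ has degree at most $A$ and discriminant at most $\Delta^A$, then at least $(\log\Delta)^2$ primes in the range
\begin{equation}
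\label{eq:range}
\log\Delta\leq p\leq(\log\Delta)^\kappa
\end{equation}
split completely in $E$.
\end{corollary}

\begin{proof}
We may assume that $E/\Q$ is Galois. On the line of real part $\theta'=(1+\theta)/2$, the partial fraction expansion gives $\zeta_E'/\zeta_E(s)\ll_A\log(\Delta|s|)$. Shifting the contour to this line, we obtain
$$
\sum_{N\mathfrak a\leq x}\Lambda(\mathfrak a)\left(1-\frac{N\mathfrak a}{x}\right)=\frac x2+O_A(x^{\theta'}\log\Delta).
$$
For $x=(\log\Delta)^\kappa$ the error term is $o(x)$, and so is the contribution of prime powers, of ramified primes and of primes of degree greater than one. Hence $\gg_Ax/\log x$ primes up to $x$ split completely.
\end{proof}

The last input is property $(\tau)$ \cite{Clo}, combined with the bounds of \cite{CHH} for matrix coefficients; see \cite[\S4]{EMMV} for the uniformity. We write $[P]=P(\Q)\backslash P(\A)$, with its invariant probability measure.

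\begin{theorem}
\label{thm:tau}
Let $P$ be a simply connected semisimple group over $\Q$, and let $Q$ be a non-compact simple factor of $P(\Q_p)$. Let $\phi,\psi\in L^2([P])$ be orthogonal to the $Q$-invariant vectors, and fixed by a subgroup of index $I$ in a parahoric subgroup of $Q$. Then, for $g\in Q$,
$$
|\langle g\phi,\psi\rangle|\leq p^{C}I\,r(g)^{-c}\|\phi\|\|\psi\|,
$$
where $r(g)$ is the $p$-adic spectral radius of $\Ad g$, and where $c,C$ depend only on $\dim P$.
\end{theorem}

\subsection{Special subvarieties and their mixing properties}
\label{sub:mixing}

A \emph{lift} of a $k$-variety $Y$ is a $k$-irreducible component $\cY$ of $\pi^{-1}(Y)$. By a \emph{component} of $\cY$ we mean a geometric irreducible component. Each of them has the form
$$
\cC=\{[z,al]\ :\ z\in X_\cC,\ l\in\Pi\},
$$
where $X_\cC$ is an irreducible analytic component of $\{z:\pi[z,a]\in Y\}$, and $\Pi$ is the stabiliser of $\cC$ in $K$. If $\Gamma_\cC$ is the stabiliser of $X_\cC$ in $G(\Q)\cap aKa^{-1}$, then $\Pi$ is the closure of $a^{-1}\Gamma_\cC a$. The group $\Gal_k$ permutes the components transitively, so they all have the same stabiliser in $G(\A_f)$.

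Let $\bar P$ be the Zariski closure of the image of $\Gamma_\cC$ in $G^{\ad}$. It is connected because $K$ is neat. We recall the following from \cite{And} and \cite[\S\S3--4]{Moo}. The group $\bar P$ is semisimple, and none of its $\Q$-factors is compact at infinity. For $z\in X_\cC$, it is normalised by the Mumford--Tate group of $z$, and $X_\cC\subseteq\bar P(\R)^+z$. The variety $Y$ is special if and only if this inclusion is an equality and $X_\cC$ contains a special point. In that case $\bar P$ is the image of the derived group of the generic Mumford--Tate group on $X_\cC$.

Let $P\to G$ be the simply connected cover of $\bar P$. We denote by $P_p$ the group $P(\Q_p)$, mapped to $G(\Q_p)$ by $g\mapsto a_p^{-1}ga_p$. This group and this map are determined by $\Pi$, so they depend only on $\cY$.

\medskip

Until the end of \S\ref{sub:points}, $Y$ is special of degree at most $\Delta$. By strong approximation, $g\mapsto[g_\infty z,g_fa]$ is a $P_p$-equivariant map from $[P]$ onto $\cC$. Let $\nu_\cC$ be the image of the invariant measure, and put
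$$
\nu_\cY=\int_{\Gal_k}\nu_{\sigma\cC}\,d\sigma.
$$
Then $\pi_*\nu_\cY=\mu_Y$, and $\nu_\cY$ is invariant under every $g\in G(\A_f)$ such that $\cY g=\cY$. When dealing with functions and measures, we regard $\cY(\CC)$ as the disjoint union of its components.

Assume that $\dim Y>0$. Let $\Gamma_0$ be the intersection of $\bar P(\R)^+$ with the image of $\Gamma_\cC$, and let $\Omega=\Gamma_0\backslash\bar P(\R)^+$. Up to isomorphism there are finitely many possibilities for $\bar P(\R)^+$ and for the symmetric space $X_\cC$. We fix a Haar measure on each of these groups; then $\Omega$ has volume $O(\Delta)$. By the theorem of Kazhdan and Margulis \cite{KM}, applied modulo the compact factors, there is $g_0\in\bar P(\R)^+$ such that, for any fixed neighbourhood $O$ of the identity,
\begin{equation}
\label{eq:KM}
\text{the image of $g_0O$ in $\Omega$ has normalised measure $\gg_O1/\Delta$.}
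\end{equation}

We say that $p$ is \emph{good} for $\cY$ if the inverse image $L_p$ of $K_p$ in $P_p$ is a parahoric subgroup.

\begin{lemma}
\label{lem:good}
The number of primes which are not good for $\cY$ is $O(\log\Delta)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a finite set of large primes which are not good. For $p\in\Sigma$, choose a maximal compact subgroup $N_p$ of $\bar P(\Q_p)$ containing $\bar P(\Q_p)\cap a_pG^{\ad}(\Z_p)a_p^{-1}$. Its inverse image in $P(\Q_p)$ is the stabiliser of a point of the building. It is therefore parahoric, and contains $L_p$ strictly.

Let $\Gamma_1$ be the group of rational points of $\bar P(\R)^+$ which lie in $N_p$ for $p\in\Sigma$, and in the image of $a_pK_pa_p^{-1}$ for all other $p$. This is a lattice containing $\Gamma_0$, and strong approximation for $P$ gives $[\Gamma_1:\Gamma_0]\geq2^{|\Sigma|}$. On the other hand, the finite subgroups of $\Gamma_1$ have bounded order, so its covolume is bounded below by \cite{KM}. Hence $2^{|\Sigma|}\ll\Delta$.
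\end{proof}

A cocharacter $\lambda$ of $G_{\Q_p}$ is \emph{small} if $\lambda(\Z_p^\times)\subseteq K_p$ and if its weights on $\Q_p^n$ are bounded by a fixed constant, chosen large enough for Lemmas~\ref{lem:adapted} and~\ref{lem:hecke} below. As $p$ is large, a small cocharacter is diagonal in some basis of $\Z_p^n$. Consequently
\begin{equation}
\label{eq:index}
\Big[K:\bigcap_{|i|\leq m}\lambda(p)^iK\lambda(p)^{-i}\Big]\leq p^{Cm}.
\end{equation}
We say that $\lambda$ is \emph{adapted} to $\cY$ if it is small, if $p$ is good, and if $\lambda$ normalises $P_p$ and acts non-trivially on each of its simple factors. Given a small cocharacter $\lambda$, we always write $t=\lambda(p)^w$, where $w$ is the constant provided by the next lemma. If $\lambda$ is adapted, we let $M_0$ be the kernel of $L_p\to\GL_n(\Z/p\Z)$, and we put $M_j=t^jM_0t^{-j}$.

\begin{lemma}
\label{lem:mixing}
There is a constant $w$ with the following property. If $\lambda$ is adapted to $\cY$, and if $\phi,\psi\in L^2([P])$ are invariant under $M_i$ and $M_j$ respectively, then
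$$
\Big|\int\phi\psi-\int\phi\int\psi\Big|\leq p^{-|i-j|}\|\phi\|\|\psi\|.
$$
\end{lemma}

\begin{proof}
We may assume that $i\neq j$ and that $\phi,\psi$ have mean zero. If $w$ is divisible enough, then $t$ acts on $P_p$ as conjugation by some $\tau\in P_p$, whose component $\tau_Q$ in each simple factor $Q$ satisfies $r(\tau_Q^{\pm1})\geq p^w$. By strong approximation, the only $P_p$-invariant functions are the constants. So the space of functions of mean zero is an orthogonal sum of subrepresentations $\mathcal H_Q$, where $\mathcal H_Q$ has no non-zero $Q$-invariant vector. It suffices to treat each $\mathcal H_Q$.

Write $\phi=\tau^i\phi_0$ and $\psi=\tau^j\psi_0$. The vectors $\phi_0,\psi_0$, and their translates by the other simple factors, are fixed by $M_0\cap Q$. This group has index at most $p^{n^2}$ in the parahoric subgroup $L_p\cap Q$. Theorem~\ref{thm:tau} gives the bound $p^{C-cw|i-j|}\|\phi\|\|\psi\|$, which suffices when $w$ is large.
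\end{proof}

\begin{lemma}
\label{lem:deviation}
Let $\lambda$ be adapted to $\cY$, with $\cY t=\cY$. Let $E\subseteq\cY(\CC)$ be an $M_0$-invariant Borel set such that $\nu_\cC(E)\leq\delta$ for every component $\cC$. Then, for all integers $j_1<\dots<j_r$,
$$
\nu_\cY\{y\ :\ yt^{j_1},\dots,yt^{j_r}\in E\}\leq(\delta+1/p)^{r-1}.
$$
\end{lemma}

\begin{proof}
The principal congruence subgroup of $\GL_n(\Z_p)$ has an Iwahori factorisation with respect to $\lambda$. It is inherited by $M_0$, because the big cell attached to $\lambda$ is compatible with $\lambda$-stable algebraic subgroups \cite[\S2.1]{CGP}. Thus $M_j=M_j^+M_j^-$, where the groups $M_j^+$ decrease with $j$ and the groups $M_j^-$ increase with $j$.

We work on one component. Let $\phi_i$ be the indicator function of $Et^{-j_i}$, which is $M_{j_i}$-invariant, and let $\Av_i$ denote averaging over $M_{j_i}$. Put $\psi_r=\phi_r$ and $\psi_i=\phi_i\Av_i\psi_{i+1}$. Since $\psi_{i+1}$ is invariant under $M_{j_i}^-$, its average over $M_{j_i}$ equals its average over $M_{j_i}^+$. The latter group fixes $\phi_1,\dots,\phi_i$, hence
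$$
\int\phi_1\cdots\phi_i\psi_{i+1}=\int\phi_1\cdots\phi_{i-1}\psi_i.
$$
It follows that $\int\phi_1\cdots\phi_r=\int\psi_1$. Now $\phi_i$ and $\psi_{i+1}$ are supported on sets of measure at most $\delta$, so Lemma~\ref{lem:mixing} yields
$$
\|\psi_i\|\leq\|\phi_i\|\int\psi_{i+1}+p^{-1}\|\psi_{i+1}\|\leq(\delta+1/p)\|\psi_{i+1}\|.\qedhere
$$
\end{proof}

\subsection{Special points of small degree}
\label{sub:points}

In order to apply the product formula on $Y$, we need a large supply of points of small height. We keep the notation of \S\ref{sub:mixing}. In the next two lemmas $\dim Y>0$.

\begin{lemma}
\label{lem:adapted}
For some prime $p\leq\Delta$, there is a cocharacter of $P_p$ which is adapted to $\cY$.
\end{lemma}

\begin{proof}
Fix a unipotent element $v\in\bar P(\R)^+$ which is non-trivial in each non-compact simple factor. Take $O$ so small that the elements of $Ov^jO^{-1}$, for $j\geq1$, are non-central in all these factors. By \eqref{eq:KM}, the sets $g_0Ov^j$ with $0\leq j\leq C\Delta$ cannot have disjoint images in $\Omega$. So $\Gamma_0$ contains an element $\gamma\in g_0Ov^jO^{-1}g_0^{-1}$ with $1\leq j\leq C\Delta$. The characteristic polynomial of $\Ad\gamma$ has integer coefficients bounded by $\Delta^C$. By Corollary~\ref{cor:primes} and Lemma~\ref{lem:good}, it splits over $\Q_p$ for some good prime $p$ satisfying \eqref{eq:range}.

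By neatness, $\gamma$ has infinite order in each $\Q$-simple quotient of $\bar P$. So each of these contains a non-trivial $\Q$-subgroup which is either unipotent or a torus split at $p$. Such a subgroup projects non-trivially to every geometric simple factor. Therefore every simple factor of $P_p$ is isotropic. The Jacobson--Morozov theorem then provides a cocharacter $\lambda$ with bounded weights which is non-trivial in each factor. After conjugation, it lies in a maximal split torus whose apartment contains the facet of $L_p$, and then $\lambda(\Z_p^\times)\subseteq L_p$.
\end{proof}

\begin{lemma}
\label{lem:onepoint}
There is a special point $y\in\cY(\overline\Q)$ such that $\deg\pi(y)\leq\Delta^C$.
\end{lemma}

\begin{proof}
Let $t\in P_p$ be given by Lemma~\ref{lem:adapted}, and let $j$ be minimal such that $p^j\geq\Delta^2$. The group $\bar P(\R)^+$ has a compact maximal torus, so its regular elliptic elements form a non-empty open set. Choose $e$ and $O$ such that $OeO^{-1}$ is contained in this set. By strong approximation there is a measure-preserving, $L_p$-invariant map $[P]\to\Omega$. By \eqref{eq:KM} and Lemma~\ref{lem:mixing}, some point of $[P]$ lies over $g_0O$ while its translate by $t^j$ lies over $g_0Oe$. This gives an element
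$$
\gamma\in G(\Q)\cap aKt^{-j}Ka^{-1}
$$
whose image in $G^{\ad}$ belongs to $g_0OeO^{-1}g_0^{-1}$. It has a unique fixed point $z$ in $X_\cC$. This point is special, because the connected centraliser of $\gamma$ in the generic Mumford--Tate group is a torus.

Put $y=[z,a]$ and $g=a^{-1}\gamma a$. Then $yg=y$, and $g$ fixes no non-zero tangent vector to $\cC$ at $y$. Both properties carry over to $\sigma y$ and $\sigma\cC$, for all $\sigma\in\Gal_k$. By Lemma~\ref{lem:thick}, at least half of the conjugates of $\pi(y)$ lie in $S_u$, where $u=C(1+h(\pi(y)))$. For each of them, write $\sigma y=[z',a']$ with $z'\in X_u$ and $a'\in a_iK$. The image $\gamma'$ of $a'ga'^{-1}$ in $G^{\ad}$ is then rational, and it fixes $z'$. As $X_{\sigma\cC}$ is totally geodesic, $z'$ is the only fixed point of $\gamma'$ on it. So $\pi(\sigma y)$ is determined by $i$, $\gamma'$ and $X_{\sigma\cC}$.

The entries of $\Ad\gamma'$ are at most $u^C$, and their denominators are at most $\Delta^C$. This leaves $(u\Delta)^C$ choices for $\gamma'$. Each $X_{\sigma\cC}$ has volume $\gg1$ inside $X_{2u}$, where the inverse image of $Y$ has total volume at most $u^C\Delta$. Altogether $\deg\pi(y)\leq(u\Delta)^C$. Since $u\ll_\eps(\deg\pi(y))^\eps$ by Theorem~\ref{thm:height}, we are done.
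\end{proof}

We say that two points of a component $\cC$ are \emph{$\rho$-close} if they can be written $[z,al]$ and $[z',al]$, with $l\in\Pi$ and with $z,z'\in X_\cC$ at distance at most $\rho$.

\begin{proposition}
\label{prop:points}
There is a pair $(\xi,\xi')$ of random points, which are $(1/\Delta)$-close on a common component of $\cY$, such that:
\begin{enumerate}
\item[(i)] $\xi$ is special, $\deg\pi(\xi)\leq\Delta^C$, and the law of $\xi$ is $\Gal_k$-invariant;
\item[(ii)] the law of $\xi'$ is within $O(1/\Delta)$ of $\nu_\cY$ in total variation;
\item[(iii)] if $F$ is a modular form, of any level and of weight at most $\Delta$, which does not vanish identically on $\cY$, then $F(\xi)=0$ with probability $O(1/\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\dim Y=0$, we take $\xi=\xi'$ with law $\nu_\cY$. Otherwise, let $t$ and $y$ be given by the two previous lemmas, and put $\rho=1/\Delta$. Choose $\sigma\in\Gal_k$, $l\in\Pi$ and $l'\in M_0$ independently for the Haar measures. Writing $\sigma y=[z,a]$, choose $z'$ uniformly in the ball of radius $\rho$ about $z$ in $X_{\sigma\cC}$. We set
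$$
\xi=[z,a]\,l\,t^j\,l',\qquad\xi'=[z',a]\,l\,t^j\,l',
$$
where $j$ is minimal such that $p^j\geq\Delta^{C_1}$, for a large constant $C_1$. Then (i) follows from \eqref{eq:index}.

By Theorem~\ref{thm:height} and Lemma~\ref{lem:thick}, we have $\pi(\sigma y)\in S_{\Delta^2}$ with probability $1-O(1/\Delta)$. Fix such a $\sigma$. The law of $[z',a]\,l$ then has a $\Pi$-invariant density with respect to $\nu_{\sigma\cC}$, bounded by $\Delta^C$. The density of $\xi'$ is obtained from it by translating by $t^j$ and averaging over $M_0$. By Lemma~\ref{lem:mixing}, it is within $p^{-j}\Delta^C$ of the constant $1$ in $L^2$. This proves (ii) when $C_1$ is large.

In (iii), $F$ vanishes identically on no component, as it is defined over $k$. At the level of $F$, the normalisation of a component is a quotient $\Gamma\backslash X_\cC$, of dimension $e$ say. Let $D$ be the zero set of $F$ on it. If a point lies within $\rho$ of $D$ then, by Lelong's inequality, the ball of radius $2\rho$ about it in $X_\cC$ meets the inverse image of $D$ in volume $\gg\rho^{2e-2}$. Integrating over $\Gamma\backslash X_\cC$ and using (F1), we find that such points have normalised measure $O(\rho^2\Delta)$. Hence (iii) follows from (ii).
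\end{proof}

\begin{corollary}
\label{cor:finite}
There are only finitely many special $k$-varieties of degree at most $\Delta$.
\end{corollary}

\begin{proof}
By (F2) and Proposition~\ref{prop:points}(iii), $Y$ is cut out by the $k$-hypersurfaces of degree at most $\Delta$ which contain all the values of $\pi(\xi)$. These values belong to the finite set of special points of degree at most $\Delta^C$.
\end{proof}

\subsection{A larger special subvariety}
\label{sub:larger}

The first lemma is a variant of the criterion of Edixhoven--Yafaev \cite{EY} and Klingler--Yafaev \cite{KY}.

\begin{lemma}
\label{lem:hecke}
Let $y\in\Sh(\overline\Q)$ be special, with $\deg\pi(y)\leq\Delta^C$. For at least $\frac12(\log\Delta)^2$ primes $p$ satisfying \eqref{eq:range}, there is a small cocharacter $\lambda$ of $G_{\Q_p}$ with the following properties. If $\cV$ is a lift of any $k$-variety $V$, and if $y\in\cV$, then:
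\begin{enumerate}
\item[(i)] $\lambda$ normalises the group $P_p$ attached to $\cV$, and acts non-trivially on each simple factor;
\item[(ii)] $V$ is special if and only if $\cV t=\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=[z,a]$, and let $T$ be the Mumford--Tate torus of $z$. By Theorem~\ref{thm:height}, its splitting field has discriminant at most $\Delta^C$, and $a_pK_pa_p^{-1}$ contains the maximal compact subgroup of $T(\Q_p)$ for all but $O(\log\Delta)$ primes. Corollary~\ref{cor:primes} gives enough primes which have this property and split completely both in $k$ and in the splitting field.

Fix one of them. The Galois conjugates of the Hodge cocharacter of $z$ are defined over $\Q_p$, have bounded weights, and generate $T$. So there is a combination $\lambda_0$ of them, with bounded integer coefficients, which pairs non-trivially with every non-trivial weight of $T$ on the Lie algebra of $G$. We put $\lambda=a_p^{-1}\lambda_0a_p$. The reciprocity law of the canonical model, applied to an id\`ele supported above $p$, gives $\sigma\in\Gal_k$ such that
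\begin{equation}
\label{eq:reciprocity}
\sigma[z,a']=[z,\lambda_0(p)^wa']\qquad\text{for all }a'\in G(\A_f).
\end{equation}

Let $\cC$ be a component of $\cV$ through $y$, described as in \S\ref{sub:mixing} with $z\in X_\cC$. The torus $T$ normalises $\bar P$. It acts non-trivially on each non-compact real factor, since it induces the Cartan involution attached to $z$. Both groups are defined over $\Q$, so $T$ acts non-trivially on every geometric simple factor. This proves (i).

Assume that $V$ is special. The points $[z,ga]$ with $g\in P(\A_f)$ are Zariski dense in $\cC$, so \eqref{eq:reciprocity} gives $\sigma\cC=\cC t$. Hence $\cV t=\cV$.

Conversely, assume that $\cV t=\cV$. Let $H$ be the stabiliser in $G(\Q_p)$ of the image of $\cC$ in $\Sh/\prod_{q\neq p}K_q$. It is the same for all components, so it is normalised by $t$. It contains the closure of $a_p^{-1}\Gamma_\cC a_p$. Since a Zariski dense subgroup of a semisimple group, if bounded at $p$, has open $p$-adic closure, $H$ contains the image of an open subgroup of $P_p$. Conjugating by powers of $t$, we see that $H$ contains the two opposite unipotent radicals of $P_p$ defined by $\lambda$. By (i) and the Kneser--Tits theorem, these generate $P_p$. Strong approximation away from $p$ now shows that $\pi[gz,a]\in\pi(\cC)$ for $g$ in a dense subgroup of $P(\R)$, hence for all $g\in P(\R)$. Therefore $X_\cC=\bar P(\R)^+z$, and $V$ is special.
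\end{proof}

\begin{lemma}
\label{lem:minimal}
Let $W$ be a $k$-variety, and let $B\geq4$. Let $Y\subseteq W$ be a special $k$-variety whose degree $\Delta$ is large in terms of $W$ and $B$, and let $\cY$ be a lift of $Y$. Then there are a special $k$-variety $V$ and a real number $s$, with $Y\subsetneq V\subseteq W$ and $\Delta^{B^{-d-2}}\leq s\leq\Delta^{B^{-2}}$, such that:
\begin{enumerate}
\item[(i)] $\deg V\leq s$, and every $k$-variety $V'$ with $Y\subseteq V'\subsetneq V$ has degree greater than $s^B$;
\item[(ii)] $\cY$ lies in a unique lift $\cV$ of $V$, and each component of $\cY$ lies in a unique component of $\cV$;
\item[(iii)] at two distinct primes $p_1,p_2$ satisfying \eqref{eq:range}, there are cocharacters adapted to $\cV$ whose associated elements $t_1,t_2$ stabilise both $\cY$ and $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq j\leq d+1$, put $s_j=\Delta^{B^{j-d-2}}$, and consider the least dimension of a $k$-variety between $Y$ and $W$ of degree at most $s_j$. This dimension does not increase with $j$, so it is the same for two consecutive indices $j$ and $j+1$. Put $s=s_j$, and let $V$ attain the minimum for $s_j$. Then (i) holds, and $V\neq Y$ because $s<\Delta$.

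By (i), (F2) and B\'ezout's theorem, $Y$ is not contained in the singular locus of $V$. Since $\pi$ is pro-\'etale, (ii) follows.

Apply Lemma~\ref{lem:hecke} to a special point of $\cY$ given by Proposition~\ref{prop:points}(i). For each of the resulting elements $t$ we have $\cY t=\cY$. So $\pi(\cV t)$ is a $k$-variety containing $Y$, of the same dimension as $V$. Its degree is at most $p^Cs\leq s^2$, by \eqref{eq:index}. If it were different from $V$, then a $k$-component of their intersection would contain $Y$ and have degree at most $s^3$, contrary to (i). Hence $\cV t=\cV$ by (ii), and $V$ is special by Lemma~\ref{lem:hecke}. Finally, Lemma~\ref{lem:good} shows that at least two of our primes are good for $\cV$.
\end{proof}

\subsection{Proof of the main results}

Everything rests on the following induction step.

\begin{proposition}
\label{prop:step}
Let $W$ be a $k$-variety, let $f$ be a bounded real Lipschitz function on $S(\CC)$, and let $0<\eps<1$. If $Y\subseteq W$ is a special $k$-variety of large enough degree, then there is a special $k$-variety $V$ such that
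$$
Y\subsetneq V\subseteq W\qquad\text{and}\qquad|\mu_Y(f)-\mu_V(f)|\leq5\eps.
$$
\end{proposition}

\begin{proof}
After rescaling $f$ and $\eps$, we may assume that $|f|\leq1/2$. Let $N$ be a large constant, independent of $f$ and $\eps$. We choose $B$ large in terms of $N$ and $\eps$, and then $\Delta=\deg Y$ large in terms of everything else. Let $V$, $s$, $\cV$, $t_1$ and $t_2$ be as in Lemma~\ref{lem:minimal}. Note that any quantity of size $\Delta^{o(1)}$ is also $s^{o(1)}$. We assume that $|\mu_Y(f)-\mu_V(f)|>5\eps$, and derive a contradiction in four steps.

\medskip
\noindent\emph{Step 1: a set which is large for $\cY$ and small for $\cV$.}
On each component $\cC$ of $\cV$, put $f_0=f\circ\pi-\nu_\cC(f\circ\pi)$. The map from components of $\cY$ to components of $\cV$ is Galois equivariant, hence $\nu_\cY(f_0)=\mu_Y(f)-\mu_V(f)$. Let $m_1=\lceil\sqrt{\log\Delta}\,\rceil$, let $m_2$ be minimal such that $p_2^{m_2}\geq s^{6\kappa N/\eps}$, and put
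$$
f_1(y)=\frac1{m_1}\sum_{0\leq i<m_1}f_0(yt_1^i),\qquad f_2(y)=\frac1{m_2}\sum_{0\leq j<m_2}f_1(yt_2^j).
$$
These functions are bounded by $1$. Along the spaces $X_\cC$, their Lipschitz constants are at most that of $f$. Since $t_1$ and $t_2$ preserve $\nu_\cY$, we have $|\nu_\cY(f_2)|>5\eps$, and so
\begin{equation}
\label{eq:large}
\nu_\cY\{|f_2|>4\eps\}\geq\eps.
\end{equation}

On the other hand, Lemma~\ref{lem:mixing} at $p_1$ gives $\nu_\cC(f_1^2)\leq3/m_1$ on every component of $\cV$. So Lemma~\ref{lem:deviation} applies at $p_2$ to the set $E=\{|f_1|>\eps\}$, with $\delta=3/(\eps^2m_1)$. By \eqref{eq:range},
$$
\delta+1/p_2\leq(\log\Delta)^{-1/3}\leq p_2^{-1/(3\kappa)}.
$$
If $|f_2(y)|>2\eps$, then $yt_2^j\in E$ for more than $\eps m_2$ values of $j$. As $p_2$ and $m_2$ are large, it follows that
\begin{equation}
\label{eq:small}
\nu_\cV\{|f_2|>2\eps\}\leq2^{m_2}p_2^{-(\eps m_2-1)/(3\kappa)}\leq s^{-N}.
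\end{equation}

\medskip
\noindent\emph{Step 2: a covering by few balls.}
Let $J=\{t_1^it_2^j:0\leq i<m_1,\ 0\leq j<m_2\}$, and let $K'=\bigcap_{g\in J}gKg^{-1}$. We have $|J|\leq(\log\Delta)^2$ and $p_1^{m_1}\leq s$. By \eqref{eq:index},
\begin{equation}
\label{eq:level}
[K:K']\leq(p_1^{m_1}p_2^{m_2})^C\leq s^{CN/\eps}\leq s^{B-2};
\end{equation}
the last inequality is the condition that we impose on $B$. Consider the morphism
$$
\Phi:\Sh_{K'}\to S^J,\qquad y\mapsto(\pi(yg))_{g\in J}.
$$
Let $Z$ be the normalisation of $\Phi(\cV)$, and let $R\leq[K:K']$ be the degree of the map $Z\to V$ given by the coordinate $g=1$. The variety $Z$ lies between the normalisations of $V$ and of the image of $\cV$ in $\Sh_{K'}$. So it is an \'etale cover of the former, and its components are quotients of the spaces $X_\cC$. Its volume is $R\deg V\leq Rs$, and $\nu_\cV$ maps to its normalised volume measure. The function $f_2$ factors through $Z(\CC)$.

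Let $D$ be the set of points of $Z(\CC)$ which lie over $S_s$ and satisfy $|f_2|>3\eps$. Take a maximal $r$-separated subset of $D$, where $r=s^{-C}$ is smaller than the injectivity radius on $S_s$ (Lemma~\ref{lem:thick}). The balls of radius $r/2$ about its points are disjoint, have volume $\gg r^{2d}$, and are contained in $\{|f_2|>2\eps\}$. By \eqref{eq:small}, it follows that
\begin{equation}
\label{eq:cover}
\text{$D$ is covered by at most $s^{C-N}R$ balls of radius $r$.}
\end{equation}

\medskip
\noindent\emph{Step 3: the auxiliary polynomial.}
Let $b=\max_i[K:K\cap t_iKt_i^{-1}]$, so that $b\leq(\log\Delta)^C$. We consider polynomials on $S^J$ which are homogeneous of degree $b$ in the projective coordinates of each factor. We claim that $R$ of the monomials are linearly independent on $\Phi(\cV)$.

To see this, take a fibre of $\Phi(\cV)\to V$ with $R$ distinct complex points. Order $J$, starting with $1$, so that each $g\neq1$ equals $g't_1$ or $g't_2$ for some earlier $g'$. Once the coordinate of index $g'$ is known, there are at most $b$ possibilities for the coordinate of index $g$. Given a point $x$ of the fibre, choose for each $g$ a form of degree $b$ which is non-zero at $x_g$ and, if $g\neq1$, vanishes at the other possibilities allowed by $x_{g'}$. The product of these forms is non-zero at $x$. It vanishes at any other point of the fibre, as one sees from the first coordinate where the two points differ. This proves the claim.

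For a polynomial $F$ as above, put $\|F(x)\|=|F(x)|/\prod_g|x_g|^b$, where $|x_g|$ is the largest absolute value of the projective coordinates of $x_g$. Consider the $2^R$ sums of distinct monomials from our independent family, and fix one of the balls in \eqref{eq:cover}. By (F3), on a concentric ball of fixed radius in $X_\cC$, each of the $|J|$ maps to projective space has a holomorphic lift of norm between $1$ and $2$. In terms of these lifts, each sum is a holomorphic function bounded by $R\,2^{b|J|}\leq e^s$. By Cauchy's inequalities, its values on the ball of radius $r$ are determined to within $e^{-s}$ by $O(s^d)$ Taylor coefficients, each known to within $e^{-2s}$. Thus each ball divides the sums into $\exp(O(s^{d+1}))$ classes, and the total number of classes is at most
$$
\exp\big(O(s^{C+d+1-N}R)\big)<2^R;
$$
this inequality is the condition that we impose on $N$. Let $F$ be the difference of two distinct sums in the same class. It has at most $R$ non-zero coefficients, all equal to $\pm1$. It does not vanish identically on $\Phi(\cV)$, and
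\begin{equation}
\label{eq:tiny}
\|F\|\leq e^{-s}\quad\text{on }D.
\end{equation}

\medskip
\noindent\emph{Step 4: the product formula.}
Through $\Phi$, we view $F$ as a modular form of level $K'$ and weight $b|J|\leq s$. By (F1) and \eqref{eq:level}, its zero divisor on the image of $\cV$ in $\Sh_{K'}$ has volume at most $s\,[K:K']\deg V\leq s^B$. If $F$ vanished on $\cY$, then a $k$-component of this divisor would project to a variety $V'$ forbidden by Lemma~\ref{lem:minimal}(i). So $F$ does not vanish identically on $\cY$.

Let $(\xi,\xi')$ be given by Proposition~\ref{prop:points}, applied to $\cY$. For $g\in J$, the point $\pi(\xi g)$ is special, of degree at most $[K:K']\Delta^C\leq\Delta^{C+1}$. By Theorem~\ref{thm:height}, its height is $s^{o(1)}$. In particular, Lemma~\ref{lem:thick} shows that $\pi(\xi)\in S_s$ with probability $1-o(1)$. Moreover $F(\xi)\neq0$ with probability $1-o(1)$, and $f_2(\xi)-f_2(\xi')=o(1)$. Combining \eqref{eq:large} and \eqref{eq:tiny}, we obtain
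\begin{equation}
\label{eq:contradiction}
\mathrm{Prob}\big(0<\|F(\xi)\|\leq e^{-s}\big)\geq\eps/2.
\end{equation}

Now $\|F\|$ is at most $R$ at archimedean places, and at most $1$ at the other places. So, whenever $F(\xi)\neq0$, the product formula gives
$$
\int_{\Gal_k}\log\frac{R}{\|F(\sigma\xi)\|}\,d\sigma\leq[k:\Q]\Big(\log R+b\sum_{g\in J}h(\pi(\xi g))\Big)\leq s^{1/2}.
$$
The integrand is non-negative, and the law of $\xi$ is Galois invariant. Hence the probability in \eqref{eq:contradiction} is at most $s^{-1/2}$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
The first theorem is the case $W=S^\circ$, $\dim Y_n=0$ of the second. Since all the measures involved are probability measures, it suffices to consider a bounded real Lipschitz function $f$. Given $\eps$, let $\Delta_0$ be such that Proposition~\ref{prop:step} applies to all special $k$-varieties in $W$ of degree greater than $\Delta_0$. Each application increases the dimension. So, starting from $Y_n$, we reach in at most $d$ steps a special $k$-variety $V_n$ such that
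$$
Y_n\subseteq V_n\subseteq W,\qquad\deg V_n\leq\Delta_0,\qquad|\mu_{Y_n}(f)-\mu_{V_n}(f)|\leq5d\eps.
$$
By Corollary~\ref{cor:finite}, there are finitely many possibilities for $V_n$. The assumption on the sequence then implies that $V_n=W$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
Among the special $k$-varieties which contain infinitely many of the $Y_n$, choose $W$ of minimal dimension. Theorem~\ref{thm:general} applies to the terms contained in $W$.
\end{proof}

\subsection{Examples}

Let $g\geq2$, $S=\mathcal A_g$ and $k=\Q$. A CM field of degree $2g$ is \emph{of Weyl type} if its Galois closure has the largest possible degree, namely $2^gg!$. Let $(x_n)$ be a sequence of distinct points of $\mathcal A_g$ with CM by fields of Weyl type, and let $F_n$ be the maximal real subfields of these fields. According to Chai and Oort \cite[\S3]{CO}, a proper special subvariety of positive dimension through $x_n$ is a Hilbert modular variety attached to $F_n$.

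If the discriminant of $F_n$ tends to infinity, the sequence is therefore strict, and the Galois orbits of the $x_n$ equidistribute in $\mathcal A_g(\CC)$. This holds whatever the endomorphism rings and the polarisations may be. If instead all the $x_n$ lie on one Hilbert modular variety, then Theorem~\ref{thm:general} shows that their Galois orbits equidistribute in the union of its conjugates.

\end{document}
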